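\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}

\begin{document}
\title[Kudla--Millson forms and mock modularity]{Kudla--Millson forms, degenerations in several variables and the failure of mock modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

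\begin{abstract}
For a polarized variation of Hodge structure of weight two, with any $h^{2,0}$ and over a base of any dimension, we express the non-holomorphic part of the Kudla--Millson generating series through theta series of the limit mixed Hodge structures. We deduce that, once $h^{2,0}\ge2$, the Noether--Lefschetz series need not be mock modular of any depth. For $h^{2,0}=2$ we give the exact criterion in terms of local monodromy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a variation of weight two with $h^{2,0}=1$ over a curve, Garc\'ia \cite{Gar} showed that the Kudla--Millson theta series is integrable. Its integral is the generating series of Noether--Lefschetz numbers plus an Eichler integral for each puncture, so that generating series is mock modular. He proposed studying the same question in several variables and for $h^{2,0}>1$; see also \cite{GT}. We compute the boundary terms in this generality. It turns out that mock modularity can fail as soon as $h^{2,0}=2$, and in that case we determine exactly when it does.

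\subsection{Main results}
Let $\overline S$ be a smooth projective variety of dimension $d$, let $D=\bigcup D_j$ be a simple normal crossing divisor, and put $S=\overline S\setminus D$. Let $\mathbb V=(\mathcal V_\Z,Q,\mathcal F^\bullet)$ be an integral polarized variation of Hodge structure (PVHS) of weight two on $S$, with $p=h^{2,0}\ge1$. We assume the following, which can be arranged by rescaling $Q$ and passing to a finite cover.

\begin{hypothesis}\label{hyp}
The lattice $\mathcal V_\Z$ is even, the monodromy of $\mathcal V_\Z^\vee/\mathcal V_\Z$ is trivial, and the local monodromies along $D$ are unipotent.
\end{hypothesis}

For $m>0$ and $\mu\in\mathcal V_\Z^\vee/\mathcal V_\Z$, let $\NL(m)_\mu\subset S$ be the locus where some $v\in\mu+\mathcal V_\Z$ with $Q(v,v)=2m$ lies in $\mathcal F^1$. These $v$ give local sections of the rank $p$ bundle $\mathcal V/\mathcal F^1$. Their localized top Chern classes add up to a class $[\NL(m)_\mu]$ of degree $2p$ supported on $\NL(m)_\mu$. It is the cycle class, with its natural multiplicities, when the codimension is $p$. Let $\NL^\infty(m)_\mu\subset D$ be the closure of the set of points where such a $v$ is a limit Hodge class (Definition \ref{def:limit}).

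We write $D_I^\circ$ for a connected stratum of $D$ lying on exactly the $D_j$ with $j\in I$, and $D_I$ for its closure. Let $W$ be its weight filtration, centered at $2$. Its link $L_I$ is a bundle over $D_I^\circ$ whose fiber is the product of $(S^1)^I$ and an open simplex. In Section \ref{sec:limit} we define a $1$-form $\theta$ on $L_I$ and, from the limit mixed Hodge structures, a Siegel theta series $\Theta_I$ of the lattice in $\Gr_2^W$ with values in $(2p-2)$-forms. With $b=2p-\dim W_1$, define a current $Z_I^-(\tau)=\sum Z_I^-(y)_{m,\mu}q^me^\mu$ by
\begin{equation}\label{eq:Zminus}
\langle Z_I^-(y)_{m,\mu},\eta\rangle=\frac{2^{b/2}}{8\pi}\int_y^\infty u^{b/2-2}\left(\int_{L_I}\theta\wedge\Theta_I(u)_{m,\mu}\wedge\eta\right)du .
\end{equation}
Here $y=\operatorname{Im}\tau$, $q=e^{2\pi i\tau}$, and $(e^\mu)$ is the standard basis of the Weil representation $\rho_{\mathcal V_\Z}$.

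\begin{theorem}\label{thm:formula}
\begin{enumerate}
\item[(i)] The Kudla--Millson theta series of $\mathbb V$ is integrable on $\overline S$ and defines a closed current. Its class $Z(\tau)\in H^{2p}(\overline S,\C)\otimes\rho_{\mathcal V_\Z}$ is a non-holomorphic modular form of weight $\operatorname{rk}(\mathcal V_\Z)/2$.
\item[(ii)] There is a convergent series $Z^+(\tau)=\sum_{m\ge0,\,\mu}Z^+_{m,\mu}q^me^\mu$ such that, as functionals on closed forms,
\[
Z(\tau)=Z^+(\tau)+\sum_IZ_I^-(\tau).
\]
\item[(iii)] We have $Z^+_{0,\mu}=\delta_{\mu,0}\,c_p(\overline{\mathcal V}/\overline{\mathcal F}{}^1)$, where bars denote canonical extensions. For $m>0$, the restriction of $Z^+_{m,\mu}$ to $\overline S\setminus\NL^\infty(m)_\mu$ is $[\NL(m)_\mu]$.
\end{enumerate}
\end{theorem}

Thus if $d=p$ and there are no limit Hodge classes, $Z^+$ is the generating series of Noether--Lefschetz numbers. The case $d=p=1$ gives the formula of \cite{Gar}; see Remark \ref{rem:curve}.

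Now let $p=2$. Call a stratum of codimension two \emph{curved} if its limit mixed Hodge structure is Hodge--Tate, so that $\dim W_0=2$, and the quadratic form
\[
\delta(v)=\det(N_1v,N_2v),\qquad v\in\Gr_2^W,
\]
has rank at least $3$. Here $N_1,N_2$ are the monodromy logarithms. We use a broad notion of mock modularity, which allows mixed forms of any depth, weight and level and any growth at the cusps (Definition \ref{def:mock}). A vector-valued series is mock modular if all its components are.

\begin{theorem}\label{thm:mock}
If $p=1$, then $Z^+$ is mock modular of depth at most one. If $p=2$ and no stratum is curved, then $Z^+$ is mock modular of depth at most two, with completion $Z$. If $p=2$ and some stratum is curved, then $Z^+$ is not mock modular of any depth.
\end{theorem}

The last assertion rules out every completion of finite depth, not only $Z$. It applies to a classical enumerative problem.

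\begin{theorem}\label{thm:example}
Let $X$ be the interior of a general hyperplane section of a smooth projective toroidal compactification of a Hilbert modular surface of level $3$, carrying a principally polarized abelian surface $\mathcal A\to X$. Let $a(m)$ be the number, with multiplicities, of triples $(E,x,f)$ with $E\in Y(3)$, $x\in X$ and $f:E\to\mathcal A_x$ a homomorphism of degree $m$ for the polarization. Then $a(m)$ is finite, and $\sum_{m>0}a(m)q^m$ is not mock modular of any depth.

Moreover, for every $p\ge2$ there is a PVHS with $h^{2,0}=p$ whose series $Z^+$ is not mock modular of any depth.
\end{theorem}

We do not give an exact criterion for $p\ge3$. Except on curves, we also do not compute the part of $Z^+_{m,\mu}$ that may be supported on $\NL^\infty(m)_\mu$.

\subsection{Relation with other works}
Divisors on toroidal compactifications of orthogonal Shimura varieties are treated in \cite{BZ,EGT}, which already give mock modularity in that case of $p=1$. Zero-cycles on them are treated in \cite{BRZ}. For $p>1$, Garc\'ia \cite{Gar2} considered certain minimal nilpotent orbits. Garc\'ia, Greer and Iribar L\'opez \cite{GGI} extended the theta series of $H^1(E)\otimes H^1(A)$ across the cusp of $\mathcal A_1$ in order to prove modularity on the open variety $\mathcal A_g$; Yao \cite{Yao} gave another proof. Theorem \ref{thm:example} concerns the same variation at points where both factors degenerate. It is a statement about the actual counts. Adding boundary contributions can restore quasimodularity, as in \cite{Lian}.

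Funke and Millson \cite{FM} extended the theta series to the Borel--Serre compactification. The formula for $\varphi_A$ in Lemma \ref{lem:average} is a version of their restriction formula. Our compactification $\widehat S$ is essentially the space of ratios of \cite{KNU}. We take from \cite{BKT} the idea of deducing bounds on the Hodge metric from the one-variable case, and the end of Section \ref{sec:NL} is a simple instance of the analysis in \cite{CDK}. The terms of finite depth are related to the indefinite theta series of \cite{Zw,FK}.

\subsection{Strategy of proof}
We show that the theta series and its transgression are bounded on a manifold with corners whose faces are the links $L_I$. Stokes' theorem then gives the derivative of $Z$ in $y$, and a mass estimate lets $y$ tend to infinity.

For the negative part of Theorem \ref{thm:mock}, we show that the modular transforms of a mock modular form oscillate along horizontal lines only at frequencies in a fixed group $N^{-1}\Z$. Averaging over cusps transfers this property to each Fourier coefficient of the curved boundary terms. Those coefficients, however, oscillate at arbitrarily small positive frequencies, and positivity prevents cancellation.

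Throughout, $B$ and $c$ are large and small positive constants that may change from line to line.

\section{Weight two PVHS near a normal crossing divisor}

We write $C$ for the Weil operator, $H(u,v)=Q(Cu,v)$ for the Hodge metric on real vectors, $|v|$ for its norm, and $v=v^++v^-$ for the decomposition into eigenvectors of $C$. Thus $|v|^2=Q(v,v)+2|v^-|^2$. A \emph{flat norm} is any fixed norm on the space of flat sections.

\subsection{Local monodromy and limit mixed Hodge structure}
We recall some results of \cite{Sch,CKS}. Near $x\in D_I^\circ$, with $I=\{1,\dots,k\}$, choose coordinates $t_1,\dots,t_d$ centered at $x$ with $D_j=\{t_j=0\}$. For $j\le k$ write $t_j=e^{2\pi iz_j}$ and $z_j=x_j+ir_j$. Let $V$ be the space of real multivalued flat sections and put $N(z)=\sum z_jN_j$.

The Hodge filtration is $e^{N(z)}F(t)$, with $F(t)$ holomorphic on the polydisk. The weight filtration $W$ of $N=N(r)$ is independent of $r\in\R_{>0}^I$. The space $W_1$ is isotropic, $W_1^\perp=W_2$, and $(W,F(0))$ is a mixed Hodge structure polarized by $N$. In particular
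\[
\Gr_2=\Prim\oplus N\Gr_4,\qquad \Prim=\ker(N:\Gr_2\to W_0).
\]
Let $\Gr_2^+$ be the real $(1,1)$ part of $\Prim$. Its orthogonal complement $\Gr_2^-$ is negative definite of dimension $b$.

\begin{definition}\label{def:limit}
A non-zero $v\in V_\Q$ is a \emph{limit Hodge class} at $x$ if $N(r)v=0$ for some $r\in\R^I_{>0}$ and $v\in e^{N(z)}F^1(0)$ for some $z\in\C^I$.
\end{definition}

Such a $v$ is a Hodge class for $e^{N(z+iRr)}F(0)$ when $R$ is large, so $Q(v,v)>0$.

To $F=e^{\sum x_jN_j}F(0)$ the $\mathrm{SL}_2$-orbit theorem \cite[Theorem 3.25, Lemma 6.60]{CKS} attaches an $\R$-split filtration $\hat F$, independent of $r$. This gives a real splitting $V=\bigoplus V_l$ of $W$ with $NV_l\subset V_{l-2}$. The theorem states that
\[
e^{iRN}F=\Big(1+\sum_{j\ge1}g_jR^{-j}\Big)e^{iRN}\hat F,\qquad g_jW_l\subset W_{l+j-1},
\]
where the series takes values in $\mathrm O(V)$. For the metric of $e^{iRN}\hat F$, the $V_l$ are orthogonal and scale by $R^{l-2}$. Hence, for the metric of $e^{iRN}F$,
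\begin{equation}\label{eq:sl2}
R^{2-l}H|_{V_l}\ \text{converges},\qquad H(V_l,V_{l'})=O(R^{l-3})\quad(l<l').
\end{equation}
The limit on $V_2$ is the majorant given by $\Gr_2^\pm$. The same holds for $\mathbb V$ along the corresponding ray, since the error is exponentially small.

\subsection{A manifold with corners}
For each ordering of $I$ put
\[
\rho_j=(r_{j+1}/r_j)^{1/2}\quad(1\le j\le k),\qquad r_{k+1}=1.
\]
Use the $\rho_j$, the $x_j$ and $t_{k+1},\dots,t_d$ as coordinates, and allow $\rho_j=0$. The functions $t_j$ are smooth in these coordinates. A change of the $t_j$ adds a smooth function to each $r_j$, and so multiplies each $\rho_j$ by a smooth positive function. The charts therefore glue to a compact manifold with corners $\widehat S$, with interior $S$ and a smooth map to $\overline S$. We always work on compact boxes in these charts.

The open boundary hypersurfaces of $\widehat S$ are the links $L_I$. The hypersurface $\rho_j=0$ corresponds to the set $\{1,\dots,j\}$, whose weight filtration we denote by $W^{(j)}$. We give $L_I$ the orientation opposite to that of $\partial\widehat S$.

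\subsection{Hodge norm estimates}
There is a basis $(e_\alpha)$ of $V_\Q$, which we take in $V_\Z$, that splits all the $W^{(j)}$. If $e_\alpha$ has weight $w_j$ for $W^{(j)}$, put $\epsilon_\alpha=\prod_j\rho_j^{2-w_j}$. We use the norm estimates of \cite[Theorem 5.21]{CKS} and \cite[\S3.4]{Kas} in the form given in \cite[\S4]{BKT}: on a chart, $|e_\alpha|\asymp\epsilon_\alpha$, and the Hodge norm of a generator of $\det\overline{\mathcal F}{}^2$ is comparable to a Laurent monomial in the $\rho_j$.

For $i<j$, the weights of $W^{(j)}$ on $\Gr_l^{W^{(i)}}$ lie in $[0,4]$ and are symmetric about $l$. So the exponents in $\epsilon_\alpha$ never have opposite signs. This is a special feature of weight two. Call $e_\alpha$ \emph{small} if some exponent is positive and \emph{large} if some exponent is negative. A small vector is $Q$-orthogonal to every basis vector that is not large. We replace the large vectors by the members of the $Q$-dual basis that correspond to the small ones; this again splits the filtrations. If $A$ is spanned by small vectors, then $A$ is isotropic and $A^\perp$ is spanned by basis vectors.

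\begin{proposition}\label{prop:metric}
The matrix $(H(e_\alpha,e_\beta)/\epsilon_\alpha\epsilon_\beta)$ extends to a smooth positive definite matrix on the chart. For any subspace $A$ spanned by basis vectors, the $H$-orthogonal projection $\pr_A:V\to A$ extends smoothly. On $L_I$, the projections to $W_1$ and $W_2$ are those given by $V=\bigoplus V_l$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the ring of smooth functions on the chart, with the $\rho_j$ inverted. By Taylor's theorem, an element of $\mathcal R$ is smooth provided that it stays bounded whenever a single $\rho_j$ tends to $0$ from a fixed interior point.

A frame $(\sigma_a)$ of $\overline{\mathcal F}{}^2$ has flat coordinates in $\mathcal R$. The determinant of $-Q(\sigma_a,\bar\sigma_{a'})$ is comparable to a monomial, so it is that monomial times a smooth positive function. The metric is computed from the $\sigma_a$ and the inverse of this matrix. Hence $H(e_\alpha,e_\beta)\in\mathcal R$. The rescaled matrix is bounded and has constant determinant, which gives the first claim.

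By \eqref{eq:sl2} and the same criterion, $H(e_\alpha,e_\beta)/\epsilon_\alpha^2$ is smooth. These functions are the coefficients of the linear equations $H(e_\alpha,\pr_Av-v)/\epsilon_\alpha^2=0$, $e_\alpha\in A$. The determinant of this system is a principal minor of the rescaled matrix, so $\pr_A$ is smooth. The last claim follows from \eqref{eq:sl2}.
\end{proof}

\section{Kudla--Millson theta series and degenerations of Hodge structure}

\subsection{Kudla--Millson forms}
We multiply forms with values in an exterior algebra by the rule $(\alpha\otimes e)(\alpha'\otimes e')=(\alpha\wedge\alpha')\otimes(e\wedge e')$. Vector-valued $1$-forms then commute. A volume form $\vol$ is applied to the component of top exterior degree.

Orient $V^-$ by $V^-\simeq V_\C/F^1$ and give it the metric volume form. For $u\in V^+$ let $\omega(u)=-\frac12(dC)u$. This is a $V^-$-valued $1$-form, and for flat $v$ we have $\omega(v^+)=(dv^-)^-$. Let $\mathbb E$ denote the mean over $\zeta\in V^+$ with density proportional to $e^{-2\pi|\zeta|^2}$. With an auxiliary $1$-form $\vartheta$, put
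\begin{equation}\label{eq:Phi}
\Phi(v)=\varphi(v)+\vartheta\wedge\psi(v)=2^pe^{-2\pi|v^-|^2}\,\mathbb E\vol\exp\big(\omega(v^++i\zeta)+\vartheta v^-\big).
\end{equation}
For $\vartheta=d\lambda/\lambda$, the form $\Phi(\lambda v)$ is the pullback of the Mathai--Quillen Thom form \cite{MQ} by the section $\lambda v^-$. Hence
\begin{equation}\label{eq:trans}
d\varphi(v)=0,\qquad\lambda\partial_\lambda\varphi(\lambda v)=d\psi(\lambda v).
\end{equation}
The form $e^{-\pi Q(v,v)}\varphi(v)$ is that of Kudla and Millson \cite{KM}; see \cite{Bra}. Put
\[
\Theta(y)_{m,\mu}+\vartheta\wedge\Psi(y)_{m,\mu}=\sum_{v\in\mu+V_\Z,\ Q(v,v)=2m}\Phi(y^{1/2}v).
\]
By \cite{KM}, the theta series $\sum\Theta(y)_{m,\mu}q^me^\mu$ is modular of weight $\operatorname{rk}(\mathcal V_\Z)/2$ for $\rho_{\mathcal V_\Z}$.

\subsection{Integration along isotropic subspaces}
Let $A\subset V$ be isotropic of dimension $2p-b$, with a lattice $A_\Z$ and the measure giving it covolume one. Identify $V_A=A^\perp/A$ with the $H$-orthogonal complement of $A$ in $A^\perp$. This space has its own decomposition $V_A^\pm$ and its own form $\omega$.

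Identify $A\oplus V_A^-$ with $V^-$ by $(a,f)\mapsto a^-+f$. Give it the oriented volume form determined by $A_\Z$ and the metric of $V_A^-$. Finally let $\kappa=d\pr_A$, a $1$-form with values in $\operatorname{Hom}(V,A)$.

\begin{lemma}\label{lem:average}
For $v\in V_A$, the form $\Phi_A(v)=\varphi_A(v)+\vartheta\wedge\psi_A(v)=\int_A\Phi(v+a)\,da$ equals
\[
2^{b/2}e^{-2\pi|v^-|^2}\,\mathbb E\vol\Big[\exp\big((\omega+\kappa)(v^++i\zeta)+\vartheta v^-\big)\Big(1+\frac1{4\pi}\sum_e(\vartheta e)\,\kappa(e^\vee)\Big)\Big].
\]
Here $\zeta\in V_A^+$, the vector $e$ runs over a basis of $A\oplus V_A^-$, and $e^\vee$ runs over the $Q$-dual basis of $CA\oplus V_A^-$.
\end{lemma}

\begin{proof}
Write an orthonormal basis of $A$ as $a_j=(\mathbf p_j+\mathbf n_j)/\sqrt2$, with $\mathbf p_j\in V^+$ and $\mathbf n_j\in V^-$ orthonormal. Put $a=\sum s_j(\mathbf p_j+\mathbf n_j)$. The factor $e^{-2\pi|s|^2}$ turns the integral into a mean over Gaussian variables $s_j$. These have the same variance $1/4\pi$ as the components $\zeta_j$ of $\zeta$ along $\mathbf p_j$. The resulting constant is $2^p/\operatorname{covol}_H(A_\Z)$, and its product with the metric volume form of $V^-$ is $2^{b/2}\vol$.

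Put $c_j=s_j+i\zeta_j$. The exponent in \eqref{eq:Phi} contains these variables through $\sum_j(c_j\omega_V(\mathbf p_j)+\vartheta s_j\mathbf n_j)$. By rotational symmetry, a non-constant monomial in the $c_l$ has mean zero. So does the product of $s_j$ with any monomial other than $c_j$, while $s_jc_j$ has mean $1/4\pi$. Since $\vartheta\wedge\vartheta=0$, the exponential of the sum has mean $1+\frac1{4\pi}\sum(\vartheta\mathbf n_j)\omega_V(\mathbf p_j)$.

It remains to express $\omega_V$ through $\omega$ and $\kappa$. The form $dH$ vanishes on $V^\pm\times V^\pm$, and $H(\omega_V(u),f)=\frac12dH(u,f)$ for $u\in V^+$, $f\in V^-$. Also $dH(u,a)=H(\kappa(u),a)$ if $a\in A$ and $u$ is $H$-orthogonal to $A$. These identities give $\omega_V=\omega+\kappa$ on $V_A^+$, and for $f\in V_A^-$
\begin{gather*}
H(\omega_V(\mathbf p_j),f)=H(\kappa(f),a_j)/\sqrt2,\\
H(\omega_V(\mathbf p_j),\mathbf n_l)-H(\omega_V(\mathbf p_l),\mathbf n_j)=H(\kappa(Ca_j),a_l).
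\end{gather*}
Now $\mathbf n_j$ is identified with $\sqrt2a_j$, and in orthonormal bases $a_j^\vee=Ca_j$ and $f^\vee=-f$. So $\sum(\vartheta\mathbf n_j)\omega_V(\mathbf p_j)=\sum(\vartheta e)\kappa(e^\vee)$.
\end{proof}

\subsection{Theta series and limit MHS}\label{sec:limit}
Take $A=W_1$, with the lattice $W_1\cap V_\Z$. By Proposition \ref{prop:metric}, everything in Lemma \ref{lem:average} extends to $L_I$. There $\omega$ comes from $\Gr_2^\pm$, and $\kappa$ is the derivative of the projection $\bigoplus V_l\to W_1$. For $f\in NV_4$ we have $f\equiv-iRNf$ modulo $e^{iRN}\hat F^1$. Hence $W_1\oplus\Gr_2^-$ is oriented by the isomorphism
\[
(a,f)\longmapsto(a-iNf,\,f)\in W_{1,\C}/F^1\oplus\Gr_{2,\C}/F^1 .
\]

Represent each point of the simplex by some $r\in\R^I_{>0}$, and put $N=N(r)$ and $\xi=\sum r_j\partial/\partial x_j$. Let $\theta$ be a $1$-form on $L_I$ with $\theta(\xi)=1$. Define
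\[
\Pi=\sum_eNe^\vee\wedge e+\sum_ff\wedge Nf\in\Lambda^2(W_1\oplus\Gr_2^-).
\]
Here $e$ runs over a basis of $V_1$, with $Q$-dual basis $e^\vee$ of $V_3$, and $f$ runs over an orthonormal basis of $N\Gr_4$. For $u\in\Gr_2^+$ let
\begin{equation}\label{eq:P}
P_I(u)=\frac1{(2p-2)!}\vol\big(\Pi\cdot(\omega(u)+\kappa(u))^{2p-2}\big).
\end{equation}
With $\Delta$ the Laplacian of $\Gr_2^+$, put
\[
\Theta_I(y)_{m,\mu}=\sum_v(e^{-\Delta/8\pi y}P_I)(v^+)\,e^{-2\pi y|v^-|^2}.
\]
The sum runs over the $v$ with $Q(v,v)=2m$ in the image of $(\mu+V_\Z)\cap W_2$ in $\Gr_2$. These are the Fourier coefficients of a Siegel theta series. By \cite[Theorem 4.1]{Bor} and the intertwining map recalled in \cite[\S3.1]{Gar}, the series $y^{b/2-2}\Theta_I$ has weight $(\operatorname{rk}(\mathcal V_\Z)/2,2)$ for $\rho_{\mathcal V_\Z}$.

The flow of $\xi$ moves the splitting by $e^{sN}$, which acts trivially on $W_1$ and on $\Gr_2$. So $\iota_\xi\omega=0$ and $\iota_\xi\kappa=-\pr_{W_1}N$. Since $N$ kills $\Gr_2^+$, Lemma \ref{lem:average} gives
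\begin{equation}\label{eq:contract}
\iota_\xi\varphi_{W_1}(v)=0,\qquad\iota_\xi\psi_{W_1}(v)=\frac{2^{b/2}}{4\pi}(e^{-\Delta/8\pi}P_I)(v^+)\,e^{-2\pi|v^-|^2}.
\end{equation}
In particular \eqref{eq:Zminus} does not depend on $\theta$ or on the scaling of $r$.

\section{Integrability of Kudla--Millson theta series}\label{sec:int}

We work in a chart and measure forms in a smooth metric on $\widehat S$. It suffices to consider one coset $\Lambda\subset\mu+V_\Z$ of $\bigoplus\Z e_\alpha$. At a given point, number the small vectors so that $\epsilon_1\le\dots\le\epsilon_n$, and set $\epsilon_{n+1}=1$. Put $A_i=\langle e_1,\dots,e_i\rangle$, $\lambda=y^{1/2}$, $M=2+|m|$ and
\[
S_i=\lambda^{-i}\sum_{v\in(\Lambda\cap A_i^\perp)/A_{i,\Z},\ Q(v,v)=2m}\Phi_{A_i}(\lambda v).
\]
We want to estimate $S_0$. Proposition \ref{prop:metric} gives the following facts.
\begin{enumerate}
\item[(F1)] The form $\kappa$ of $A_i$ is bounded in the flat norm. So are the vectors $e_j^\vee\in CA_i$ for $j\le i$.
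\item[(F2)] The vectors $e_\alpha/\epsilon_\alpha$ in $A_i^\perp\setminus A_i$ give a basis of $V_{A_i}$ whose Gram matrix and its inverse are bounded. In particular, unit vectors of $V_{A_i}$ have flat norm $O(1/\epsilon_{i+1})$.
\item[(F3)] In this basis, $\omega$ is a combination with bounded coefficients of the differentials of the coordinates and the forms $d\log\epsilon_j=O(1/\epsilon_j)$, $j>i$.
\end{enumerate}

\begin{lemma}\label{lem:poisson}
For $\lambda$ bounded away from zero, $S_i\ll(M\lambda/\epsilon_{i+1})^B$. If $\epsilon_i\le c/M$, then
\[
S_{i-1}-S_i\ll(M\lambda/\epsilon_i)^B\exp\big(-c/(\lambda\epsilon_i)^2\big).
\]
For $m<0$ both bounds hold with an additional factor $e^{-3\pi|m|y}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:average} and (F1)--(F3), the summand of $S_i$ is $e^{-2\pi y|v^-|^2}$ times a polynomial on $V_{A_i}$ of bounded degree, with coefficients $O((\lambda/\epsilon_{i+1})^B)$. The lattice has minimum $\gg\epsilon_{i+1}$, and $|v|^2=2m+2|v^-|^2$. This gives the first bound.

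In $S_{i-1}$, a vector with $Q(v,e_i)\ne0$ has $|v|\gg1/\epsilon_i$, hence $|v^-|\gg1/\epsilon_i$. Such vectors contribute within the second bound. For the others, $Q(v,v)$ is invariant under translation by $e_i$, and we apply Poisson summation along $\Z e_i$. The zero mode gives $S_i$. The image of $e_i$ in $V_{A_{i-1}}$ has norm $\asymp\epsilon_i$, so the $l$-th mode carries a factor $\exp(-cl^2/(\lambda\epsilon_i)^2)$. Finally, if $m<0$, every term has $|v^-|^2\ge2|m|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}(i)]
Sum the second bound over the $i$ with $\epsilon_i\le c/M$, and then use the first. On all of $\widehat S$ we obtain
\begin{equation}\label{eq:bounded}
\Theta(y)_{m,\mu},\ \Psi(y)_{m,\mu}\ll(M\lambda)^B,
\end{equation}
with the additional factor if $m<0$. So the theta series converges uniformly on $\widehat S$ and is integrable.

By the lemma, $S_0$ extends continuously to each $L_I$, with value $S_{\dim W_1}$. We can therefore apply Stokes' theorem on $\widehat S$: use a partition of unity, integrate over the region where all $\rho_j\ge\varepsilon$, and let $\varepsilon\to0$ by dominated convergence.

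A form of top degree on $L_I$ equals $\theta$ wedged with its contraction with $\xi$. Forms pulled back from $\overline S$ are killed by $\iota_\xi$. So \eqref{eq:contract} shows that $\Theta(y)_{m,\mu}$ has no boundary term, that is, its current is closed. The class inherits modularity from the theta series.
\end{proof}

For a closed form $\eta$ on $\overline S$, the same argument applied to \eqref{eq:trans} gives
\begin{equation}\label{eq:anomaly}
\begin{split}
2y\,\partial_y\int_S\Theta(y)_{m,\mu}\wedge\eta&=-\sum_I\int_{L_I}\Psi(y)_{m,\mu}\wedge\eta\\
&=-\sum_I\frac{2^{b/2}}{4\pi}\,y^{b/2-1}\int_{L_I}\theta\wedge\Theta_I(y)_{m,\mu}\wedge\eta .
\end{split}
\end{equation}
The last equality holds stratum by stratum. The power of $y$ comes from the factor $\lambda^{-\dim W_1}$ and the degree $2p-2$ of $P_I$.

\section{Generating series of Noether--Lefschetz cycles}\label{sec:NL}

To integrate \eqref{eq:anomaly} we show that little mass stays very near the boundary as $y\to\infty$. In a chart put $R=r_1=\prod\rho_j^{-2}$.

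\begin{proposition}\label{prop:mass}
For a smooth form $\eta$ of degree $2d-2p$ on $\overline S$, and for $m\ge0$ and $\lambda\ge2$,
\[
\int_{R\ge\lambda^{1/4}}|\Theta(y)_{m,\mu}\wedge\eta|+\sum_I\int_{L_I}|\Psi(y)_{m,\mu}\wedge\eta|\ll M^B\lambda^{-c}.
\]
\end{proposition}

\begin{proof}
We treat the interior and the faces together, with $R=\infty$ on the faces. By \eqref{eq:bounded} we may assume that $\lambda$ exceeds any fixed power of $M$.

\emph{Step 1: reduction to few terms.} Let $\ell=\log\lambda$, and at each point let $i$ be the number of $\epsilon_j\le1/(\lambda\ell)$. By Lemma \ref{lem:poisson}, replacing $S_0$ by $S_i$ causes an error smaller than any power of $1/\lambda$. So does discarding the terms of $S_i$ with $\lambda|v^-|>\ell$. Call the remaining $v$ \emph{relevant}. They satisfy $|v|^2\ll M$.

Fix a large constant $K$. For some $T\in\{M^K,M^{K^2},\dots,M^{K^{k+1}}\}$, every $\rho_j$ is either at most $T^{-K}$ or at least $T^{-1}$. Let $J$ be the set of indices of the first kind. It is non-empty because $R\ge\lambda^{1/4}$. Put $j_0=\min J$ and $A=\sum_{j\in J}W_1^{(j)}$, so that $A\supset A_i$. Below, the exponent in $T^B$ is independent of $K$.

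For relevant $v$ and $e_\alpha\in A$, the integer $Q(v,e_\alpha)$ is $O(MT^{-K})$, hence zero. So $v\in A^\perp$, and its class in $V_A$ has flat norm $O(T^B)$. The projection of $v$ to the isotropic subspace $A/A_i$ has norm at most $\sqrt2|v^-|$, so its flat coordinates are $O(\ell^2)$. Since $\pr_A$ is bounded, $v$ has flat norm $O(T^B\ell^2)$ modulo $A_i$. Thus only $O((T\ell)^B)$ vectors are ever relevant. We fix $A_i$, $J$, $T$ and $v$, and work on the region where these choices occur.

\emph{Step 2: the vectors $N_1v,\dots,N_{j_0}v$ are linearly dependent.} The operators $N_1,\dots,N_{j_0}$ kill $A$, because they lower $W^{(j)}$ by two for $j\ge j_0$. Put $N'=\sum_{j\le j_0}(r_j/r_1)N_j$. On the open face $\rho_{j_0}=0$, the image of $N'V$ in $\Gr_2$ lies in $\Gr_2^-$. It is orthogonal to $A$, so its image in $V_A$ lies in $V_A^-$. By continuity this remains true where $\rho_j=0$ for all $j\in J$.

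Our point is within $O(T^{-K})$ of such a point, and along the segment between them the involution of $V_A$ has derivative $O(T^B)$. Therefore, for every $\alpha$,
\[
Q(N'v,e_\alpha)=-Q(v,N'e_\alpha)\ll T^B(T^{-K}+\ell/\lambda).
\]
The Gram determinant of the $N_jv$, for the flat Euclidean norm of the basis $(e_\alpha)$, obeys a bound of the same form. It is a rational number with bounded denominator, so it vanishes if $K$ is large.

Choose a unit vector $(n_j)_{j\le j_0}$ such that $N=\sum n_jN_j$ kills $v$. Let $\xi'=\sum n_j\partial/\partial x_j$.

\emph{Step 3: contraction with $\xi'$.} The $t_j$ with $j\le j_0$ are $O(e^{-\sqrt R})$. Up to errors of this size times powers of $R$ and $\lambda$, the flow of $\xi'$ acts on the Hodge structure by $e^{sN}$. Up to such errors,
\[
\iota_{\xi'}\eta=0,\qquad\iota_{\xi'}\omega(u)=-(Nu)^-,\qquad\iota_{\xi'}\kappa(u)=-\pr_{A_i}Nu .
\]
The Hodge operator norm of $N$ is $O(1/r_{j_0})=O(T^B/R)$. Since $N$ kills $A$, the flat norm of $Nu$ is $O(T^B|u|)$.

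Expand $\lambda^{-i}\Phi_{A_i}(\lambda v)$ by Lemma \ref{lem:average}, assigning one factor $\lambda^{-1}$ to each component in $A_i$. Put $u=\lambda v^++i\zeta$. Before taking the mean, we get a sum of products of scalars of size $O(\ell)$ and components of
\begin{equation}\label{eq:factors}
\omega(u),\qquad\lambda^{-1}\kappa(u),\qquad\lambda^{-1}\kappa(f),\qquad\lambda^{-2}\kappa(e_j^\vee),
\end{equation}
where $f\in V_{A_i}^-$ is a unit vector. Since $Nv=0$, we have $Nu=N(-\lambda v^-+i\zeta)$. So the contraction of each form in \eqref{eq:factors} with $\xi'$ is $O((T\ell)^B(1+|\zeta|)\lambda^{-1/4})$.

\emph{Step 4: the area formula.} Consider the following functions: the coordinates of the chart, the $\log\epsilon_j$ with $j>i$, and the coordinates of $\lambda v^-$ in the basis of (F2). All are $O(\ell)$ on our region. We have $\kappa(v^+)=\kappa(v^++v^-)-\kappa(v^-)$ and $\omega(v^+)=(dv^-)^-$. So by (F1)--(F3), each form in \eqref{eq:factors} is a combination of the differentials of these functions, with coefficients $O((T\ell)^B(1+|\zeta|))$.

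A form $\alpha$ of top degree equals $(\sum n_jdx_j)\wedge\iota_{\xi'}\alpha$. Our integrand is therefore bounded by $(T\ell)^B\lambda^{-1/4}$ times a finite sum of Jacobians $|df_1\wedge df_2\wedge\cdots|$ of the listed functions.

The functions and the regions are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}, in a family with parameters $\lambda,T,v$. The number of isolated points in a fiber of $(f_1,f_2,\dots)$ is thus uniformly bounded. By the area formula each Jacobian has integral $O(\ell^B)$. Since $T$ is at most a fixed power of $M$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}(ii) and (iii)]
By the proposition and \eqref{eq:bounded}, the integrals \eqref{eq:Zminus} converge and have polynomial growth in $m$, with an additional factor $e^{-3\pi|m|y}$ for $m<0$. Integrating \eqref{eq:anomaly} gives (ii), where $Z^+_{m,\mu}$ is the limit of $[\Theta(y)_{m,\mu}]$ as $y\to\infty$. This limit vanishes for $m<0$.

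Fix $m\ge0$. Where $R\le\lambda^{1/4}$, we have $i=0$ in Step 1. Suppose that there are non-zero relevant vectors at a sequence of such points tending to $x\in D$, with $\lambda\to\infty$. We claim that one of them is a limit Hodge class at $x$.

Pass to a subsequence converging in $\widehat S$, and let $A$ be spanned by the $e_\alpha$ with $\epsilon_\alpha\to0$. As in Step 1, the vectors lie in $A^\perp\subset W_2$ and are bounded modulo $A$. Their projections to $A$ have flat norm $O(R\ell/\lambda)$. So they are bounded, and we may assume that they all equal $v$. Since $v^+$ is a Hodge class and $e^{-N(z)}v^-$ has flat norm $O(R^3\ell/\lambda)=o(1)$, we get
\[
v-N(z)v\in F^1(t)+o(1).
\]
Here $N(z)v\in W_{0,\C}$ and $W_{0,\C}\cap F^1(0)=0$, so $N(z)v$ is bounded. In the limit, $v\in e^{N(z')}F^1(0)$ for some $z'$. Moreover $N(r)v$ is bounded while all $r_j\to\infty$, so the kernel of $r\mapsto N(r)v$ meets $\R^I_{>0}$. This proves the claim.

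In particular $\NL(m)_\mu$ is closed in $\overline S\setminus\NL^\infty(m)_\mu$. Let $m>0$, and let $\eta$ be closed with compact support in this open set. By the claim and the proposition, a neighbourhood of $D$ contributes $o(1)$ to $\int\Theta(y)_{m,\mu}\wedge\eta$. On the remaining compact part of $S$, the Thom forms concentrate on the zero locus, and the integral tends to $\langle[\NL(m)_\mu],\eta\rangle$.

If $m=0$ there are no limit Hodge classes, so only $v=0$ survives. The form $\varphi(0)$ is the top Chern form of $\mathcal V/\mathcal F^1$. It is integrable and represents the Chern class of the canonical extension \cite[Corollary 5.23]{CKS}.
\end{proof}

\begin{remark}\label{rem:curve}
Let $p=d=1$. In the notation of \cite[\S3.3]{Gar}, $P_I=\vol\Pi$ equals $2(r_1/\mathrm{disc})^{1/2}$ in type II, where $b=0$, and $(r_2/\mathrm{disc})^{1/2}$ in type III, where $b=1$. So \eqref{eq:Zminus} is Garc\'ia's boundary term. A limit Hodge class $v$ contributes to $Z^+$ its order of vanishing in $\overline{\mathcal V}/\overline{\mathcal F}{}^1$ at the puncture. To see this, apply Stokes' theorem on $R\le\lambda^{1/4}$ to $\varphi(\lambda v)=dd^c\int_y^\infty e^{-2\pi u|v^-|^2}du/u$. Thus the Noether--Lefschetz divisor is to be taken on $\overline S$.
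\end{remark}

\section{Mock modularity}

For $\tau\in\mathbb H$ and $w\in-\mathbb H$ put $y=(\tau-w)/2i$. The formulas above correspond to $w=\bar\tau$, and at fixed $\tau$ we have $\partial_w=\frac i2\partial_y$. The following is the usual recursive definition \cite[\S3.3]{Man}, without growth conditions.

\begin{definition}\label{def:mock}
Let $f(\tau,w)$ be holomorphic and modular of weight $(k,0)$ under the diagonal action of a subgroup of finite index in $\mathrm{Mp}_2(\Z)$. It has \emph{depth zero} if $\partial_wf=0$. It has \emph{depth at most $n$} if $\partial_wf$ is a finite sum
\begin{equation}\label{eq:depth}
\sum_jy^{l_j-2}\,\overline{g_j(\bar w)}\,f_j(\tau,w),
\end{equation}
where $g_j$ is a holomorphic modular form of weight $l_j$, and $f_j$ has weight $(k+l_j-2,0)$ and depth at most $n-1$.

By induction, as $w\to-i\infty$ such an $f$ is a finite sum of terms $f_{\alpha\beta}(\tau)y^\alpha\log^\beta y$, up to an exponentially small error. Its \emph{holomorphic part} is $f^+=f_{00}$. A \emph{mock modular form of depth at most $n$} is a finite sum of such holomorphic parts, possibly of different weights.
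\end{definition}

\subsection{Boundary terms for $p\le2$}
A form $\eta$ of degree $2d-2p$ vanishes on $D_I$ unless $|I|\le p$. If $p=1$, the terms \eqref{eq:Zminus} are those of Remark \ref{rem:curve}, multiplied by $[D_I]$. Their derivatives have the form \eqref{eq:depth} with $l_j\in\{0,\frac12\}$ and $f_j$ holomorphic theta series. This proves Theorem \ref{thm:mock} for $p=1$. For $p=2$ we need a variant of Zwegers' theta series.

\begin{lemma}\label{lem:line}
Let $\Lambda$ be a rational coset of a lattice of signature $(n,1)$. Let $c_0,c_1,c_2$ be rational vectors such that $c_1+tc_2$ spans a negative line for all $t>0$. Use this line to define $v^\pm$ and the scalar form $\omega$, and put $P(u)=Q(u,c_0)\omega(u)$. Then
\[
f=y^{1/2}\int_{t>0}\sum_{v\in\Lambda}(e^{-\Delta/8\pi y}P)(v^+)\,e^{-2\pi y|v^-|^2}q^{Q(v,v)/2}
\]
has depth at most one and is bounded as $w\to-i\infty$.
\end{lemma}

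\begin{proof}
Modularity follows from \cite[Theorem 4.1]{Bor}. We may assume that $c_1,c_2$ are independent. Let $\mathbf n$ be the unit vector along $c_1+tc_2$ and write $v^-=s\mathbf n$, so that $\omega(v^+)=ds$. Without the power of $q$, the summand is
\[
Q(v,c_0)e^{-2\pi ys^2}ds+d\big(Q(\mathbf n,c_0)e^{-2\pi ys^2}/4\pi y\big).
\]
Multiplying by $y^{1/2}$ and applying $\partial_y$ gives the differential of
\[
e^{-2\pi ys^2}\Big(\tfrac12y^{-1/2}s\,Q(v^+,c_0)-\tfrac1{8\pi}y^{-3/2}Q(\mathbf n,c_0)\Big).
\]
Consider the end $t=0$; the other end is symmetric. If $c_1$ is negative, the sum of this expression over $v$ has the form \eqref{eq:depth}. The $f_j$ are holomorphic theta series of $c_1^\perp$, and the $g_j$ are unary theta series of weight $\frac12$, or cuspidal ones of weight $\frac32$.

If $c_1$ is isotropic, use Poisson summation along $c_1$. Only the zero mode of the vectors in $c_1^\perp$ survives, and the integral defining $f$ converges. The boundary value is $y^{-2}$ times a holomorphic theta series of $c_1^\perp/c_1$, times a multiple of the finite limit of $H(c_0,c_1)/|c_1|^2$. In each case $\partial_yf$ is integrable at infinity.
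\end{proof}

\begin{proposition}\label{prop:terms}
Let $p=2$ and let $\eta$ be closed. If $D_I$ is not curved, then $\partial_w\langle Z_I^-,\eta\rangle$ has the form \eqref{eq:depth}, with $l_j\in\{0,\frac12\}$ and with $f_j$ of depth at most one and bounded as $w\to-i\infty$.

If $D_I$ has codimension two and is Hodge--Tate, then
\begin{equation}\label{eq:curved}
\partial_yZ_I^-(y)_{m,\mu}=-\frac{[D_I]}{4\pi y}\int_0^\infty J_t\sum_v\Big(|\omega_tv^+|^2-\frac{\|\omega_t\|^2}{4\pi y}\Big)e^{-2\pi yh_v(t)}\,dt .
\end{equation}
Here $\Gr_2^\pm$ is defined by $\mathsf N_t=N_1+tN_2$. We write $h_v(t)=|v^-|^2$ and $\omega=\omega_t\,dt$. The norm $\|\omega_t\|$ is the Hilbert--Schmidt norm, and $J_t=|\det(\mathsf N_t:\Gr_2^-\to W_0)|$ is computed with the lattice measure on $W_0$.
\end{proposition}

\begin{proof}
We may assume $N\ne0$.

\emph{Divisors.} The decomposition $\Gr_2=\Prim\oplus N\Gr_4$ is flat and rational, so $\omega$ has no component in $N\Gr_4$. By \eqref{eq:P}, $P_I=0$ unless $n=\dim\Gr_4\le1$. On a finite cover of $D_I^\circ$, the series $\Theta_I$ is then a finite sum of products of an antiholomorphic theta series of weight $n/2$ and a theta series of $\Prim$.

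If $h^{2,0}(\Prim)=0$, then $b=n$ and $\Prim$ has finite monodromy. The second factor integrates to a definite theta series with a quadratic polynomial. This has the form $f_0(\tau)+f_1(\tau)/y$ and has depth at most one.

Otherwise $h^{2,0}(\Prim)=1$ and $b=n+2$, and $\Pi$ is a constant volume element of $W_1\oplus N\Gr_4$. Then $y$ times the second factor is a multiple of the Kudla--Millson series of $\Prim$. We apply the case $p=1$ on a normal crossing compactification of the cover that maps to $D_I$.

\emph{Codimension two.} Only the restriction of $P_I$ to a fiber of $L_I$ matters. Take $r=(1,t)$ and $\theta=dx_1$; the fiber is oriented by $dx_1\,dx_2\,dt$. For $u\in\Gr_2^+$ we have $\omega(u)\in\mathsf N_t\Gr_4$ and
\[
\kappa(u)=-N_2u\,(dx_2-t\,dx_1),\qquad\mathsf N_t\omega_tu=N_2u.
\]
The last identity follows by differentiating $\mathsf N_tv^-=\mathsf N_tv$. Thus $P_I=0$ unless $h^{2,0}(\Prim)=0$ and $W_0\ne0$.

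If $\dim W_0=1$, then $b=1$, and only the part of $\Pi$ in $\Lambda^2V_1$ contributes. Its volume is an affine function $\nu_1+t\nu_2$. On $\ker\mathsf N_t$ we have
\begin{equation}\label{eq:linear}
(\nu_1+t\nu_2)N_2u=(\nu_1N_2-\nu_2N_1)u.
\end{equation}
So $\partial_yZ_I^-$ is $y^{-2}$ times a series as in Lemma \ref{lem:line}.

If $\dim W_0=2$, the structure is Hodge--Tate and $b=2$. Under $(a,f)\mapsto a-i\mathsf N_tf$, the bivector $\Pi$ becomes $\sum_f\mathsf N_tf\wedge i\mathsf N_tf$. Likewise $\theta\wedge\kappa(u)\omega(u)$ becomes $dx_1dx_2dt\otimes(N_2u\wedge iN_2u)$. Hence $\theta\wedge P_I(u)=J_t|\omega_tu|^2dx_1dx_2dt$, which gives \eqref{eq:curved}.

Suppose finally that $\delta$ has rank at most two. The map $(N_1,N_2)$ sends $\Gr_2$ onto a space of $2\times2$ matrices, and $\delta$ is the pullback of the determinant. If this space has dimension two, then $\ker\mathsf N_t$ is constant and $\omega=0$. Otherwise it is a hyperplane tangent to the cone $\det=0$.

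In the latter case, for suitable rational coordinates on $W_0$, the first coordinate of $\mathsf N_t$ is $(\nu_1+t\nu_2)Q(\cdot,f)$ for a fixed rational vector $f$. This vector lies in $\Gr_2^-$ for all $t$, and the complementary negative line moves in $f^\perp$. Up to a constant, the scalar $J_t\omega_tu$ is the second coordinate of \eqref{eq:linear}. So \eqref{eq:curved} is a finite sum of products of $y^{-3/2}$, an antiholomorphic unary theta series, and a series as in Lemma \ref{lem:line}.
\end{proof}

This proves the second assertion of Theorem \ref{thm:mock}. From now on suppose that there is a curved stratum, and let $\eta$ be the $(d-2)$-th power of a K\"ahler form. Pairing with $\eta$, write
\begin{equation}\label{eq:ZGE}
Z=Z^++G+E.
\end{equation}
Here $E=\sum E_m(y)q^m$ is the sum of the curved terms and $G$ is the sum of the others. Note that $\langle[D_I],\eta\rangle>0$ for every curved stratum.

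\subsection{Estimates for curved strata}
The following lemma shows in particular that $E$ extends holomorphically in $(\tau,w)$.

\begin{lemma}\label{lem:estimate}
Let $0<s\le1$, $u>0$ and $2\operatorname{Re}y=s+u$. Put $Y=|y|/(s\operatorname{Re}y)$. Then
\[
\sum_m|E_m'(y)|\,e^{-2\pi ms}\ll Y^B\begin{cases}u^{-1}\log(2/u),&u\le1,\\ u^{-1-c},&u\ge1.\end{cases}
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $t\le1$ in \eqref{eq:curved}. Together with $e^{-2\pi ms}$, the exponential there has absolute value
\[
\mathsf e(v)=\exp(-\pi s|v^+|^2-\pi u|v^-|^2).
\]

Let $A\subset\Gr_2$ be the image of $W_1^{(1)}$. It is isotropic, of dimension $a\le2$. The metric on $\Gr_2$ is a rational function of $t$ with rational coefficients. By Proposition \ref{prop:metric}, the projection $\pr_A$, the form $t^{-1}H|_A$ and the metric on $A^\perp/A$ are regular at $t=0$, and the last two remain positive definite. The identities in the proof of Lemma \ref{lem:average} then give the first of the estimates
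\begin{equation}\label{eq:end}
\omega_t=\iota/2t+O(1),\qquad J_t\ll t^{a/2}.
\end{equation}
Here $\iota(e^+)=e^-$ for $e\in A$, and $\iota$ vanishes on the orthogonal complement of these $e^+$. The second estimate holds because $\mathsf N_te^-=tN_2e$ for $e\in A$.

\emph{Vectors in $A^\perp$.} Apply Poisson summation to the lifts of $v_0\in A^\perp/A$. As in Lemma \ref{lem:average}, the Fourier transform cancels $e^{-\Delta/8\pi y}$ in the directions $e^+$. By \eqref{eq:end}, the mode $l\in\Z^a$ contributes at most
\[
Y^B\mathsf e(v_0)|y|^{-a/2}\Big(1+|v_0^+|^2+\frac{|l|^2}{t^3|y|^2}\Big)\exp\Big(-\frac{c|l|^2}{tY|y|}\Big)
\]
to the integrand. Summing over $l$, the lifts of $v_0$ contribute
\begin{equation}\label{eq:coset}
\ll Y^Bt^{-1/2}(1+|v_0^+|^2)\,\mathsf e(v_0).
\end{equation}
The negative index of $A^\perp/A$ is at most two. So the sum of \eqref{eq:coset} over $v_0$ is $\ll Y^Bt^{-1/2}\max(1,1/u)$.

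\emph{The case $u\ge1$.} We need a power saving in the integral. Vectors outside $A^\perp$ have $|v|\gg t^{-1/2}$, so their total contribution to the integrand is $O(Y^B)$. With \eqref{eq:coset}, the range $t\le t_1$ therefore contributes $O(Y^Bt_1^{1/2})$.

For $t\ge t_1$, all norms are comparable up to powers of $t_1$. The term with $\|\omega_t\|^2$ has an extra factor $1/y$. For the other term, note that $\sigma(t)=\mathsf N_tv$ is affine in $t$ and comparable in size to $v^-$, and that
\[
|\omega_tv^+|^2\ll t_1^{-B}|v|\,(|\sigma'|+|\sigma|).
\]
Since $\int_0^1(|\sigma'|+|\sigma|)e^{-u|\sigma|^2}dt\ll u^{-1/2}$, this range contributes $O(Y^Bt_1^{-B}u^{-1/2})$. Take $t_1$ to be a small negative power of $u$.

\emph{The case $u\le1$.} It remains to treat the $v$ for which $\beta=Q(v,\cdot)|_A$ is non-zero. In $A\oplus CA$, the positive and negative coordinates of $v$ differ by a vector of size $\asymp|\beta|t^{-1/2}$. Hence, for fixed $\beta$,
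\begin{equation}\label{eq:count}
\sum_v(1+|v^+|)^3\mathsf e(v)\ll Y^Bt^{-a/2}u^{a/2-1}e^{-csu|\beta|^2/t}.
\end{equation}
An additional factor $|v|$ costs $(su)^{-1/2}$. The sum of \eqref{eq:count} over $\beta\ne0$ is $\ll Y^Bu^{-1}e^{-csu/t}$. So any part of the integrand with coefficients $O(1/t)$ satisfies the required bound. By \eqref{eq:end} this settles $a=2$.

For $a=1$, write a unit vector of $A$ as $(\mathbf p+\mathbf n)/\sqrt2$. Put $v_1=H(v,\mathbf p)$ and $z=H(v,\mathbf n)-v_1$. Then $|z|\asymp|\beta|t^{-1/2}$, and both $z'/z$ and $J_t'/J_t$ are $O(1/t)$. The only term left is $\frac14J_tt^{-2}(v_1^2-1/4\pi y)e^{-2\pi yh_v}$. From \eqref{eq:end},
\[
v_1'=\frac z{2t}+O\Big(\frac{|v^+|}t+|v|\Big),\qquad h_v'=\frac{v_1z}t+O\Big(\frac{|v^+|^2}t+|v^+||v|\Big).
\]
Therefore
\[
\frac d{dt}\Big(\frac{J_tv_1}{tz}e^{-2\pi yh_v}\Big)=\frac{J_t}{t^2}\Big(\frac12-2\pi yv_1^2+O\Big(Y^B(1+|v^+|)^3\frac{1+t|v|}{|z|}\Big)\Big)e^{-2\pi yh_v}.
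\]
The boundary term at $t=0$ vanishes, and those at $t=1$ sum to $O(Y^B/u)$. By \eqref{eq:count} the error terms contribute
\[
\ll Y^Bu^{-1/2}\log(2/u)\int_0^1t^{-3/2}(1+tu^{-1/2})e^{-csu/t}dt\ll Y^Bu^{-1}\log(2/u).\qedhere
\]
\end{proof}

\subsection{Modular transforms of mock modular forms}
Fix $s\in(0,\frac12]$. For $\fa\in\Q\cap[0,1)$ with denominator $n_\fa$, choose $\gamma=\gamma_\fa\in\mathrm{Mp}_2(\Z)$ with
\[
\gamma\tau=\mathfrak b-\frac1{n_\fa^2(\tau-\fa)},\qquad0\le\mathfrak b<1.
\]
Put $w_\fa=\fa-i/n_\fa^2$, so that $\gamma w_\fa=\mathfrak b-i$. Let $\Delta_Nf(\tau)=f(\tau+N)-f(\tau)$. Call a family $(f_\fa)$ of functions on $\mathbb H$ \emph{tame} if there are positive integers $N,B$ such that, for every $K$,
\[
\Delta_N^Kf_\fa(\fa+x+is)\ll_Kn_\fa^B|x|^{B-K}\qquad(|x|\to\infty),
\]
uniformly in $\fa$. We may replace $N$ by a multiple, so sums of tame families are tame.

\begin{lemma}\label{lem:tame}
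If $f^+$ is mock modular, the family $f^+|\gamma_\fa$ is tame, for the slash operator of any weight. The families $G(\tau,w_\fa)$ and $(G|\gamma_\fa)(\tau,w_\fa)$ are tame.
\end{lemma}

\begin{proof}
Collect $f$ and all the $f_j$ occurring in its recursive definition into a vector $\mathbf f$. Then $\partial_w\mathbf f=\mathsf A\mathbf f$, where $\mathsf A$ is strictly triangular and its entries are sums of terms $y^{l-2}\overline{g(\bar w)}$. Iterated integration along the vertical ray below $w$ gives a unipotent fundamental solution $U(\tau,w)$ whose expansion at $w=-i\infty$ has constant term $1$. We have $\mathbf f=U\mathbf f^+$, and $\mathbf f^+$ is periodic.

The matrix $U$ is holomorphic for all $\tau\in\C$ with $y\notin(-\infty,0]$. The translates $\mathbf f|\gamma$ satisfy finitely many systems of the same kind, with solutions $U_\gamma$. If $j(\gamma,\tau)$ is the diagonal matrix of automorphy factors, then
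\[
\mathbf f^+(\gamma\tau)=U(\gamma\tau,\mathfrak b-i)^{-1}\,j(\gamma,\tau)\,U_\gamma(\tau,w_\fa)\,(\mathbf f|\gamma)^+(\tau).
\]
For large $|x|$, the three matrices are holomorphic on the disk $|\tau-\fa-x|\le|x|/2$. They are $O((n_\fa|x|)^B)$ there, since holomorphic modular forms satisfy $g(z)\ll1+(\operatorname{Im}z)^{-B}$. The last factor belongs to a finite set of periodic functions. Cauchy's estimates now give the first claim.

For the second, write $G=\mathbf u(\tau,w)\mathbf f^+(\tau)$, where $\mathbf u$ is a further iterated integral of the same kind, and argue in the same way.
\end{proof}

\begin{lemma}\label{lem:fourier}
Suppose that the families $Z^+_\mu|\gamma_\fa$ are tame for all $\mu$. Then there is an $N$ with the following property. Fix $m\in\Z$, take the component $\mu=0$, and define a distribution $T_m$ in a real variable $h$ by
\[
y^2E'_m(y)=\langle T_m,e^{-2\pi yh}\rangle,\qquad\operatorname{Re}y=s/2.
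\]
Then $T_m$ is smooth outside $N^{-1}\Z$.
\end{lemma}

\begin{proof}
Use the slash operator of $\rho_{\mathcal V_\Z}$. By Section \ref{sec:limit}, the form $\partial_wE\,dw$ is invariant. So $E_\fa=E-E|\gamma_\fa$ is independent of $w$. Evaluating at $w_\fa$, and using \eqref{eq:ZGE} and the modularity of $Z$, we see that $(E_\fa)$ is tame.

Now evaluate at $w=\fa-i\varepsilon$, with $\tau=\fa+\sigma$ and $\sigma=x+is$. We have $\operatorname{Im}\gamma\tau=s/|n_\fa\sigma|^2$ and $\operatorname{Im}\gamma w=-1/(n_\fa^2\varepsilon)$. For $\varepsilon\le n_\fa^{-2}$, the second bound of Lemma \ref{lem:estimate} gives
\begin{equation}\label{eq:cusp}
E_\fa(\fa+\sigma)=\sum_{m'}E_{m'}(y)e^{2\pi im'(\fa+\sigma)}+O\big((n_\fa|x|)^B\varepsilon^c\big),\qquad y=\frac{\sigma+i\varepsilon}{2i}.
\end{equation}
Moreover, for every fixed $\alpha>0$,
\begin{equation}\label{eq:weighted}
\sum_{m'}(1+|m'|)^\alpha|E_{m'}(y)|e^{-2\pi m's}\ll|x|^B\varepsilon^{-2\alpha}.
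\end{equation}
To see this, apply Lemma \ref{lem:estimate} to $(s\pm u',u\mp u')$ with $u'=\frac12\min(s,u)$. This inserts a factor $e^{2\pi|m'|u'}$. Then integrate over $u\ge\varepsilon$.

Let $n_0\ge|x|$ be an integer. Take $\varepsilon=n_0^{-B'}$, with $B'$ fixed so that the error in \eqref{eq:cusp} is $O(1/n_0)$ for $n_\fa\le2n_0$. Multiply the $0$-component of \eqref{eq:cusp} by $e^{-2\pi im\fa}$. Average over $\fa=j/n$ with $0\le j<n$, and then over $n_0<n\le2n_0$.

A term $m'\ne m$ survives only when $n$ divides $m'-m$. By the divisor bound its weight is $O(|m'-m|^\alpha/n_0)$. With $\alpha=1/(4B')$, these terms contribute $O(|x|^Bn_0^{-1/2})$ by \eqref{eq:weighted}. Replacing $y$ by $\sigma/2i$ in the main term costs $O(\varepsilon|x|^B)$. By tameness,
\[
\Delta_N^K\big(E_m(\sigma/2i)\big)\ll_{K,m}n_0^B|x|^{B-K}+|x|^Bn_0^{-1/2}.
\]

Take $n_0$ to be a large power of $|x|$, and then take $K$ large. The left side is then smaller than any prescribed power of $1/|x|$. So the Fourier transform of $x\mapsto E_m(\sigma/2i)$ is smooth outside $N^{-1}\Z$. Differentiation and multiplication by $y^2$ preserve this property. Finally, $e^{-2\pi yh}$ has frequency $h/2$ in $x$.
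\end{proof}

\subsection{Proof of Theorem \ref{thm:mock}}
Suppose that $Z^+$ is mock modular. By Lemma \ref{lem:tame}, Lemma \ref{lem:fourier} applies. At each end of each curved stratum, the limit metric on $A^\perp/A$ is rational. We enlarge $N$ so that the limits of $|v_0^-|^2$, for lattice vectors $v_0\in A^\perp/A$, all lie in $N^{-1}\Z$. We will find a singularity of some $T_m$ in the interval $(0,1/N)$.

\emph{A small critical value.} Fix a curved stratum, and put $N'=N_1+N_2$. Since $\delta$ has rank at least three, there is a lattice vector $u_0\in\Gr_2$ with $N'u_0=0$ and $N_2u_0\ne0$. For the same reason $\delta$ does not vanish on any hyperplane. So there is a lattice vector $e$ with $N'e$ proportional to $N_2u_0$ and $\delta(e)\ne0$.

Let $v=nu_0+e$, with $n$ a large integer. Then $\delta(v)=\delta(e)\ne0$, so $h_v$ is everywhere positive. On the other hand
\[
\mathsf N_tv=N'e+(t-1)(nN_2u_0+N_2e)
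\]
is $O(1/n)$ for a suitable $t=1+O(1/n)$. Hence $h_v$ has a local minimum at some $t_0$ near $1$, with value $h_0\in(0,1/N)$. There $\omega_tv^+\ne0$, since $\mathsf N_t\omega_tv^+=N_2v-N_2v^-$. Put $m=Q(v,v)/2$.

\emph{The ends are smooth near $h_0$.} Insert into \eqref{eq:curved}, for any curved stratum, a smooth cutoff supported very near $t=0$. Test the resulting distribution against $\chi(h)e^{iXh}$, where $\chi$ is supported near $h_0$. If both supports are small, the only vectors $v'$ that contribute lie in $A^\perp$ and have a class $v_0$ with $h_{v_0}(0)=0$. There are finitely many such classes of norm $2m$.

For these vectors $h_{v'}=h_{v_0}+\frac12|\pr_Av'|^2$. Wherever $\chi(h_{v'})\ne0$, we get
\[
t\,\partial_th_{v'}=\tfrac12|\pr_Av'|^2+O(t)\ge h_0/4.
\]
There all derivatives of $h_{v'}$ with respect to $\log t$ are bounded, and those of the amplitudes in \eqref{eq:curved} are $O(t^{-2})$.

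Split the integral smoothly at $t=|X|^{-K}$. The upper range involves $O(|X|^K)$ vectors, and repeated integration by parts in $\log t$ shows that it decreases rapidly in $X$. By \eqref{eq:coset} the lower range contributes $O(|X|^{B-K/2})$. Since $K$ is arbitrary, this part of $T_m$ is smooth near $h_0$. The same holds at $t=\infty$.

\emph{The rest is singular at $h_0$.} We choose the cutoffs with values in $[0,1]$ and vanishing near $t_0$. Push forward the measures $J_t|\omega_tv'^+|^2dt$ and $J_t\|\omega_t\|^2dt$, multiplied by the complementary cutoff, by the maps $h_{v'}$. Sum over the $v'$ of norm $2m$ and over the curved strata, with weights $\langle[D_I],\eta\rangle$. This gives locally finite \emph{positive} measures $\nu_1$ and $\nu_2$.

By \eqref{eq:curved}, the remaining part of $T_m$ is a non-zero multiple of $2\nu_1'-\nu_2$. It must be smooth near $h_0$. So $\nu_1'$ is a measure there, and $\nu_1$ has a bounded density. But the critical point $t_0$ of $h_v$ alone gives
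\[
\nu_1([h_0-\varepsilon,h_0+\varepsilon])\gg\varepsilon^{1/2}.
\]
This contradiction proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:example}}
Take $\mathbb V=H^1(E)\otimes H^1(\mathcal A)$ on the affine surface $S=Y(3)\times X$, with the product compactification. The lattice is even and unimodular, Hypothesis \ref{hyp} holds, and $p=2$. Hodge classes of norm $2m$ are homomorphisms of degree $m$.

Both factors degenerate totally at their punctures. So $\Gr_2=0$ along the boundary curves, and these carry no limit Hodge classes. At a corner the structure is Hodge--Tate and $(N_1,N_2):\Gr_2\to W_0^{\oplus2}$ is bijective. Thus $\delta$ has rank four, and the corners are curved.

We next exclude limit Hodge classes at the corners. At a puncture of $X$, the nilpotent orbit in $\mathbb H^2$ is $z\beta+\tau_0$. Here $\beta\in\R^2_{>0}$ is the ray of the boundary curve and $\tau_0\in\C^2$. Let $z'$ be the period of $E$. A class in $W_2$ is Hodge when
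\[
z'\alpha=\alpha'(z\beta+\tau_0)+\alpha'',
\]
where $\alpha,\alpha',\alpha''$ lie in the real quadratic field, embedded in $\R^2$. For a limit Hodge class we also have $r_1\alpha=r_2\alpha'\beta\ne0$. Taking imaginary parts gives $\operatorname{Im}\tau_0\in\R\beta$. This condition defines a circle in each boundary curve, and almost every hyperplane section avoids these circles.

So $\NL^\infty(m)$ is empty. By Section \ref{sec:NL}, $\NL(m)$ is then a compact analytic subset of the affine surface $S$, hence finite. By Theorem \ref{thm:formula}, $Z^+$ equals $\sum a(m)q^m$ up to its constant term. Constants are mock modular, so the first assertion follows from Theorem \ref{thm:mock}.

For $p>2$, take the external direct sum of $\mathbb V$ with $p-2$ copies of the variation with $h^{2,0}=1$ on a compact Shimura curve of suitable level. The form $\varphi$ is multiplicative in direct sums. So one component of the new series is $gZ^+$, where $g$ is a holomorphic modular form with non-zero constant term. Choose $s$ so that none of the finitely many translates $g|\gamma$ vanishes on $\operatorname{Im}\tau=s$. If $gZ^+$ were mock modular, then dividing by these periodic functions would show that $Z^+|\gamma_\fa$ is tame. This is the only property of $Z^+$ used in the contradiction above.\qed

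\end{document}
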